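\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}

\begin{document}
\title[Additive functions and product representations]{Additive functions, linear patterns and simultaneous product representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_i(n)=a_in+b_i$, $1\le i\le k$, be pairwise non-proportional integral linear forms with $a_i>0$.
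A $k$-tuple of positive rationals is called representable if it is a product of integer powers of
tuples $(L_1(n),\dotsc,L_k(n))$ with $n$ large.
We prove that, for some $m$, every tuple of positive integers $r_i\equiv1\pmod{a_i^m}$ is representable.
This solves Elliott's problem of simultaneous product representation for any number of linear forms.
It also proves K\'atai's conjecture that completely additive functions with
$f_1(n+1)+\dotsb+f_k(n+k)\equiv0\pmod1$ are integer-valued.
Finally, we extend the Erd\H os--Wintner theorem to sums of any number of shifted additive functions.
\end{abstract}

\maketitle

\section{Introduction}

By an \emph{additive function} we mean a map $f$ from the positive integers to an abelian group
such that $f(mn)=f(m)+f(n)$ for coprime $m$ and $n$.
It is \emph{completely additive} if this holds for all $m$ and $n$.

The factorizations of neighbouring integers are believed to be unrelated, apart from the obvious congruence constraints.
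One way to test this belief, which goes back to Erd\H os~\cite{Er46},
is to ask which relations can hold between the values of additive functions at such integers.
In the 1980s K\'atai conjectured that the next question has a positive answer (see~\cite{K84,CKP}).

\begin{ques}\label{q:katai}
Let $f_1,\dotsc,f_k$ be real completely additive functions such that $f_1(n+1)+\dotsb+f_k(n+k)$ is an integer for every $n$.
Must every $f_i$ be integer-valued?
\end{ques}

K\'atai proved this for $k\le4$, and some other particular relations were treated in~\cite{CKP}.
By duality, Question~\ref{q:katai} asks whether the tuples $(n+1,\dotsc,n+k)$ generate the group $\Q_+^k$,
where $\Q_+$ is the multiplicative group of positive rationals.
It is thus a special case of the problem of simultaneous product representation raised by Elliott~\cite{E85}.

\begin{ques}\label{q:elliott}
Let $a_in+b_i$, $1\le i\le k$, be pairwise non-proportional forms with $a_i>0$.
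Do all positive integers $r_1,\dotsc,r_k$ that satisfy suitable congruence conditions admit a representation
\[r_i=\prod_j(a_in_j+b_i)^{\varepsilon_j},\qquad i=1,\dotsc,k,\]
with the same integers $n_j$ and the same signs $\varepsilon_j=\pm1$ for every $i$?
\end{ques}

The theory for two forms is developed in~\cite{E85}, and Elliott and Kish~\cite{EK} determined the group generated by
the ratios $(a_1n+b_1)/(a_2n+b_2)$.
For more forms one meets higher correlations of multiplicative functions, which are the subject of Elliott's conjecture~\cite{E94}.
The closest result we know for general $k$ is the ``99\% version'' of that conjecture proved by Ter\"av\"ainen~\cite{Te24}.
It concerns functions whose values are roots of unity of bounded order.
It therefore does not prevent the quotient of $\Q_+^k$ by the representable tuples from being a large divisible group.

One of our steps resembles an idea from topological dynamics.
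Chen, Li and L\"u~\cite{CLL} characterized $\Delta$-transitivity, a property of a $k$-fold product system,
by the entering time sets of one point.
They observed that if the entering time set of a single target contains an instance of every pattern $n\mathbf a+\mathbf b$,
then $k$ different targets can be reached at once, because the differences between the targets can be absorbed in the offsets $\mathbf b$.
In Section~3 we give a similar argument for completely additive functions.
It shows that a function which vanishes at most primes satisfies no non-trivial relation.

In Section~4 we deduce a pairwise independence lemma from a theorem of Ter\"av\"ainen~\cite{Te18} on binary correlations.
In Section~5 we apply it at the first scale at which a solution of a $k$-term relation becomes visible.
At that scale two of the $k$ terms are rarely non-zero together, so binary information is enough.
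It follows that the quotient group above is finitely generated.

In Section~6 we treat the characters of finite order and answer Questions~\ref{q:katai} and~\ref{q:elliott} positively for all $k$.
The conditions $r_i\equiv1\pmod{a_i^m}$, for a fixed $m$, are sufficient (Theorem~\ref{thm:main}).

There is a statistical counterpart of these questions.
The Erd\H os--Wintner theorem describes the real additive functions that have a limiting distribution.
Hildebrand~\cite{H88} found its analogue for $f(n+1)-f(n)$, and Elliott~\cite{E94} treated sums of two additive functions.
For more summands the natural conditions are easily seen to be sufficient,
but to our knowledge their necessity has remained open.

\begin{ques}\label{q:ew}
For which real additive functions $f_1,\dotsc,f_k$ does the sum $f_1(n+h_1)+\dotsb+f_k(n+h_k)$ have a limiting distribution?
\end{ques}

Section~7 gives a complete answer (Theorem~\ref{thm:ew}).
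The argument resembles that of Section~5, but we vary the size of the functions instead of the scale.

\section{Preliminaries}

We write $\N$ for the positive integers and $\Z_+$ for the non-negative integers.
The letters $p$ and $p'$ always denote primes.
The symbols $\Z_p$, $\Q_p$ and $v_p$ have their usual $p$-adic meaning.

\subsection{Additive functions and patterns}
A completely additive function $f:\N\to A$ extends uniquely to a homomorphism $\Q_+\to A$.
Its \emph{support} is the set of primes $p$ with $f(p)\ne0$.
The \emph{mass} of a set $S$ of primes is $\mu(S)=\sum_{p\in S}1/p$, and $S$ is \emph{thin} if $\mu(S)<\infty$.
The number of primes in $S$ that divide $n$ is denoted by $\omega_S(n)$.

A \emph{pattern} of length $k$ is a tuple $L=(L_1,\dotsc,L_k)$ of forms $L_i(n)=a_in+b_i$, with $a_i,b_i\in\N$, such that
\[\Delta(L):=\prod_ia_i\prod_{i<j}|a_ib_j-a_jb_i|\ne0.\]
Given a pattern, we put $a=a_1\dotsm a_k$ and $c_i=ab_i/a_i$. The integers $c_i$ are distinct, and
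\begin{equation}\label{eq:common}
(a/a_i)L_i(n)=an+c_i.
\end{equation}
For $q\in\N$, a pattern is \emph{$q$-admissible} if for each $p\nmid q$ there is an $n$ with $p\nmid L_1(n)\dotsm L_k(n)$.
This is automatic when every prime factor of $k!\,\Delta(L)$ divides $q$.

\subsection{Furstenberg families}
A \emph{Furstenberg family} is a collection of subsets of $\N$ that is closed under passing to supersets.
For $\mathbf a\in\N^k$, the family $\F[\mathbf a]$ used in~\cite{CLL} consists of the sets $F$ such that,
whatever $\mathbf b\in\Z_+^k$ is given, $n\mathbf a+\mathbf b\in F^k$ for some $n\in\N$.
We need a variant that allows for fixed prime divisors.

\begin{de}
For $q\in\N$, let $\F_q$ be the family of all $F\subset\N$ with the following property:
for every $k$ and every $q$-admissible pattern $L$ of length $k$, there is $n\in\N$ with $L(n)\in F^k$.
\end{de}

For $g:\N\to A$ we call $N(g,0)=\{n\in\N:g(n)=0\}$ the \emph{entering time set} of $g$ into $\{0\}$.

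\subsection{Correlations and moments}
For multiplicative functions $G,G'$ bounded by $1$, put
\[\mathbb D(G,G';x)^2=\sum_{p\le x}\frac{1-\operatorname{Re}G(p)\overline{G'(p)}}p.\]
We use the usual triangle inequalities for $\mathbb D$, and two standard estimates.
The quantity $\mathbb D(1,n^{it};x)^2$ equals $\log(1+|t|\log x)+O(1)$ for $|t|\le1$.
By the Vinogradov--Korobov bound, it is at least $\frac13\log\log x-O(1)$ for $1\le|t|\le x^2$.

Our two deep inputs both concern binary correlations.

\begin{thm}[{\cite[Corollary 1.5]{Tao}}]\label{thm:tao}
Let $(L_1,L_2)$ be a pattern, and let $G,G'$ be multiplicative functions bounded by $1$.
Suppose that $\inf_{|t|\le Cx}\mathbb D(G,\chi(n)n^{it};x)\to\infty$ for every Dirichlet character $\chi$ and every $C\ge1$. Then
\[\sum_{n\le x}\frac{G(L_1(n))G'(L_2(n))}n=o(\log x).\]
\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{Te18}}]\label{thm:ter}
Fix $h\in\N$. Let $x\to\infty$ along a sequence, and let $w=w(x)\to\infty$ with $w\le\log x$.
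Let $G,G':\N\to[-1,1]$ be multiplicative functions, which may depend on $x$.
Put $M(G)=x^{-1}\sum_{x\le n\le2x}G(n)$, and suppose that for all fixed $r,q\in\N$,
\[\frac1x\sum_{\substack{x\le n\le2x\\ n\equiv r\ (\mathrm{mod}\ q)}}G(n)=\frac{M(G)}q+o(1).\]
Then
\[\frac1{\log w}\sum_{x/w<n\le x}\frac{G(n)G'(n+h)}n=M(G)M(G')+o(1).\]
\end{thm}

We also need classical moment bounds. The first is the Tur\'an--Kubilius inequality together with Elliott's
high-power version of it, and the second is due to Ruzsa.

\begin{thm}[\cite{E80,R83}]\label{thm:mom}
Let $u$ be a real function on the primes, and put $u(n)=\sum_{p\mid n}u(p)$.
The following hold for all large $y$, with absolute constants.
\begin{enumerate}
\item For $j=2$ and $j=4$,
\[\frac1y\sum_{n\le y}\Bigl|u(n)-\sum_{p\le y}\frac{u(p)}p\Bigr|^j
\ll\Bigl(\sum_{p\le y}\frac{u(p)^2}p\Bigr)^{j/2}+\sum_{p\le y}\frac{|u(p)|^j}p.\]
\item For every $c\in\R$,
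\[\frac1y\sum_{n\le y}(u(n)-c)^2\gg\min_{\lambda\in\R}\sum_{p\le y}\frac{(u(p)-\lambda\log p)^2}p.\]
\end{enumerate}
\end{thm}

\section{The connection between entering time sets and prescribed values}

The next proposition is the arithmetic version of the characterization of $\Delta$-transitivity in~\cite[Section~5]{CLL}.
Multiplication by an integer plays the role that an iterate of the map plays there.

\begin{prop}\label{prop:targets}
Let $g:\N\to A$ be completely additive and let $q\in\N$. The two statements below are equivalent.
\begin{enumerate}
\item $N(g,0)\in\F_q$.
\item For every $q$-admissible pattern $L$ and all pairwise coprime $m_1,\dotsc,m_k\in\N$ prime to $\Delta(L)$,
there is $n\in\N$ with $g(L_i(n))=g(m_i)$ for $i=1,\dotsc,k$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) $\Rightarrow$ (2) Put $M=m_1\dotsm m_k$. By the Chinese remainder theorem there is $n_0\in\N$ with
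$L_i(n_0)\equiv m_i\pmod{m_i^2}$ for all $i$. The forms
\[L_i'(t)=L_i(n_0+M^2t)/m_i\]
make up a pattern, and we check that it is $q$-admissible.
If $p\mid m_i$, then $L_i'(t)\equiv1\pmod p$.
Moreover $p\nmid L_j'(t)$ for $j\ne i$, because $p\mid L_i(n_0)$ and $p\nmid\Delta(L)$.
If $p\nmid qM$, then $n_0+M^2t$ runs through all classes modulo $p$, and the admissibility of $L$ applies.
Hence there is $t\in\N$ with $g(L_i'(t))=0$ for all $i$, and we take $n=n_0+M^2t$.

(2) $\Rightarrow$ (1) Take $m_1=\dotsb=m_k=1$.
\end{proof}

\begin{lem}\label{lem:thin}
Let $S$ be a thin set of primes, none of which divides $q$. Then $\{n:\omega_S(n)=0\}\in\F_q$.
\end{lem}

\begin{proof}
Let $L$ be a $q$-admissible pattern. Choose $z\ge\max a_i$ with $\mu(S\cap(z,\infty))<1/(2k)$,
and let $Q$ be the product of the primes in $S\cap[1,z]$.
There is $n_0\in\N$ such that every $L_i(n_0)$ is prime to $Q$.
Consider the integers $L_i(n_0+Qt)$ with $1\le t\le T$. They are prime to $Q$ and of size $O(T)$.
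For each $i$, a prime $p>z$ divides at most $T/p+1$ of them.
So at most $T/2+O(T/\log T)$ values of $t$ produce a multiple of a prime in $S$.
For large $T$ some value remains.
\end{proof}

\begin{prop}\label{prop:rigid}
Let $L$ be a pattern, and let $q$ be divisible by every prime factor of $k!\,\Delta(L)$.
Let $g_1,\dotsc,g_k:\N\to A$ be completely additive functions whose supports are thin and contain no divisor of $q$.
If $\sum_ig_i(L_i(n))$ is constant on $\N$, then $g_1=\dotsb=g_k=0$.
\end{prop}

\begin{proof}
Put $g=(g_1,\dotsc,g_k):\N\to A^k$. Lemma~\ref{lem:thin} gives $N(g,0)\in\F_q$,
so statement (2) of Proposition~\ref{prop:targets} holds.
Taking every $m_j$ equal to $1$, we see that the constant is $0$.
Now let $p\nmid q$. Taking $m_i=p$ and $m_j=1$ for $j\ne i$, we get $g_i(p)=0$.
\end{proof}

\section{Pairwise independence}

In this section $x$ tends to infinity along a sequence, and $w=w(x)\to\infty$ satisfies $w\le\sqrt{\log x}$.
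The symbols $\PP$ and $\E$ refer to a random integer $n\in(x/w,x]$ chosen with probability proportional to $1/n$.

Partial summation gives the following three facts. First,
\begin{equation}\label{eq:class}
\PP(n\equiv r\ (\mathrm{mod}\ d))=1/d+O(w/x)
\end{equation}
uniformly in $r$ and $d$.
Second, if $h$ is fixed and $|H|\le(\log x)^{O(1)}$ on $[1,2x]$, then $\E H(n+h)=\E H(n)+o(1)$.
Third, if the averages $y^{-1}\sum_{n\le y}H(n)$ are $O(1)$ for $x/w\le y\le x$, then
\begin{equation}\label{eq:avg}
\E H(n)=\frac1{\log w}\int_{x/w}^x\Bigl(\frac1y\sum_{n\le y}H(n)\Bigr)\frac{dy}y+o(1).
\end{equation}

\begin{de}
A \emph{weight} is a function $u$ from the primes to $[-1,1]$, depending on $x$, such that
\begin{enumerate}
\item $u(p)=0$ for $p>x$;
\item $\|u\|^2:=\sum_pu(p)^2/p=O(1)$;
\item $u(p)\to0$ for every fixed $p$.
\end{enumerate}
For a weight $u$ we put $\tilde u(n)=\sum_pu(p)(1_{p\mid n}-1/p)$.
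\end{de}

The primes in $(x/w,x]$ have mass $o(1)$.
Therefore \eqref{eq:class}, \eqref{eq:avg} and Theorem~\ref{thm:mom}(1) show that, for fixed $h\in\Z_+$,
\begin{equation}\label{eq:mom}
\begin{gathered}
\E\tilde u(n+h)=o(1),\qquad \E\tilde u(n+h)^2\ll\|u\|^2+o(1),\\
\E\tilde u(n+h)^4\ll\|u\|^4+\|u\|^2\max_pu(p)^2+o(1).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:orth}
If $u,v$ are weights and $h,h'\in\Z_+$ are fixed and distinct, then
\[\E\,\tilde u(n+h)\tilde v(n+h')=o(1).\]
\end{lem}

\begin{proof}
By symmetry and a shift, it suffices to consider $\E\,\tilde u(n)\tilde v(n+h)$ with $h\in\N$.
By linearity we may assume $u,v\ge0$.
Fix $0<\varepsilon<1/10$, and write $u=u_1+u_2+u_3$ according to the ranges
\[p\le x^\varepsilon,\qquad x^\varepsilon<p\le x^{1-2\varepsilon},\qquad x^{1-2\varepsilon}<p\le x.\]
Split $v$ in the same way.

Since $\|u_3\|^2,\|v_3\|^2\ll\varepsilon$, the pairs $(u_1,v_3)$ and $(u_3,v_1)$ contribute $O(\sqrt\varepsilon)+o(1)$,
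by \eqref{eq:mom} and the Cauchy--Schwarz inequality.

The pairs $(u_1,v_1)$, $(u_1,v_2)$ and $(u_2,v_1)$ involve $O(x^{1-\varepsilon})$ pairs of primes. By \eqref{eq:class},
\[\E\Bigl(1_{p\mid n}-\frac1p\Bigr)\Bigl(1_{p'\mid n+h}-\frac1{p'}\Bigr)
=1_{p=p'}\Bigl(\frac{1_{p\mid h}}p-\frac1{p^2}\Bigr)+O(w/x).\]
The error terms add up to $o(1)$. So do the diagonal terms, by dominated convergence, since $u(p)\to0$ for each $p$.

It remains to treat $u'=u_2+u_3$ and $v'=v_2+v_3$. For fixed $z,z'\in[0,1]$ define multiplicative functions with values in $[0,1]$ by
\[G_z(n)=\prod_{p\mid n}(1-zu'(p)),\qquad G'_{z'}(n)=\prod_{p\mid n}(1-z'v'(p)).\]
We have $G_z(n)=\sum_{d\mid n}\kappa(d)$, where $\kappa(d)=\prod_{p\mid d}(-zu'(p))$ for squarefree $d$, and $\kappa(d)=0$ otherwise.
If $\kappa(d)\ne0$, then $d$ has no prime factor up to $x^\varepsilon$.
There are $O_\varepsilon(x/\log x)$ such $d\le2x$, and for large $x$ they are all prime to a given $q$. Hence, for fixed $r$ and $q$,
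\[\frac1x\sum_{\substack{x\le n\le2x\\ n\equiv r\ (\mathrm{mod}\ q)}}G_z(n)=\frac{B(z)}q+o(1),
\qquad B(z):=\sum_{d\le2x}\frac{\kappa(d)}d.\]
Define $B'(z')$ from $v'$ in the same way. Theorem~\ref{thm:ter} yields
\[\E\,G_z(n)G'_{z'}(n+h)-B(z)B'(z')=o(1).\]
The left side is a polynomial of degree at most $2/\varepsilon$ in each of $z$ and $z'$.
Interpolation on a fixed finite grid shows that each of its coefficients is $o(1)$. The coefficient of $zz'$ gives
\[\E\Bigl(\sum_{p\mid n}u'(p)\Bigr)\Bigl(\sum_{p\mid n+h}v'(p)\Bigr)
=\Bigl(\sum_p\frac{u'(p)}p\Bigr)\Bigl(\sum_p\frac{v'(p)}p\Bigr)+o(1).\]
The two sums on the right are $O_\varepsilon(1)$.
By the first estimate in \eqref{eq:mom}, the pair $(u',v')$ thus contributes $o(1)$.
Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{lem}\label{lem:sets}
Let $S,S'$ be sets of primes whose indicator functions are weights, and let $h,h'\in\Z_+$ be fixed and distinct. Then
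\begin{enumerate}
\item $\E\,\omega_S(n+h)\,\omega_{S'}(n+h')=\mu(S)\mu(S')+o(1)$;
\item $\E\,\omega_S(n+h)(\omega_S(n+h)-1)\le\mu(S)^2+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:orth} and \eqref{eq:mom}.
For (2), sum \eqref{eq:class} over the moduli $pp'\le2x$ with $p\neq p'$ in $S$.
There are $O(x\log\log x/\log x)$ of them, so the total error is $o(1)$.
\end{proof}

\section{Finite generation}

We now show that a solution of a $k$-term relation which vanishes at the small primes has thin support.
This brings it within the reach of Section~3.

\begin{prop}\label{prop:first}
For every pattern $L$ there is a number $P$ with the following property.
Let $A$ be an abelian group, and let $g_1,\dotsc,g_k:\N\to A$ be completely additive functions that vanish at all primes $p\le P$.
If $\sum_ig_i(L_i(n))=0$ for all $n\in\N$, then every $g_i$ has thin support.
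\end{prop}

\begin{proof}
Suppose that there is a counterexample for each $P$ in a sequence tending to infinity.
Let $S_i$ be the support of $g_i$, and put $\eta=1/(2ka)$.
Let $x$ be the least integer with
\[\max_i\mu(S_i\cap[1,x])\ge\eta,\]
and put $T_i=S_i\cap[1,x]$. Then $x>P$.
Passing to a subsequence and renumbering, we may assume that $x$ increases and that
\[\mu(T_1)=\eta+o(1),\qquad\mu(T_i)\le\eta+o(1)\quad(1\le i\le k).\]
The indicator functions of the $T_i$ are weights.
We use Section~4 with $w=\sqrt{\log x}$, and abbreviate $\omega_i=\omega_{T_i}(n+c_i)$.

Once $P\ge a$, identity \eqref{eq:common} shows that $\sum_ig_i(n+c_i)=0$ for every $n\in a\N$.
We claim that, whenever $n+\max_i c_i\le x$,
\begin{equation}\label{eq:cover}
1_{a\mid n}\,\omega_1\le\omega_1(\omega_1-1)+\sum_{j=2}^k\omega_1\omega_j+\sum_{p\in T_1}1_{p^2\mid n+c_1}.
\end{equation}
Indeed, \eqref{eq:cover} can fail only if $a\mid n$, $\omega_1=1$, $\omega_j=0$ for all $j\ge2$,
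and the prime $p\in T_1$ dividing $n+c_1$ divides it exactly once.
In that case $\sum_ig_i(n+c_i)=g_1(p)\ne0$, which is impossible.

Take expectations in \eqref{eq:cover}. The boundedly many excluded values of $n$ contribute $o(1)$.
By \eqref{eq:class}, the left side has mean $\eta/a+o(1)$, and the last sum has mean $O(1/P)+O(w/\sqrt x)=o(1)$.
Lemma~\ref{lem:sets} bounds the other terms, and we obtain
\[\eta/a\le k\eta^2+o(1)=\eta/(2a)+o(1),\]
a contradiction.
\end{proof}

For a pattern $L$, let $\Gamma(L)$ be the subgroup of $\Q_+^k$ generated by the ratios $L(n)L(n')^{-1}$ with $n,n'\in\N$.
Let $A(L)=\Q_+^k/\Gamma(L)$, written additively.
Denote by $\pi_i(r)\in A(L)$ the class of the tuple with $r$ in the $i$th place and $1$ elsewhere.
The functions $\pi_i$ are completely additive, their values generate $A(L)$, and $\sum_i\pi_i(L_i(n))$ is constant on $\N$.

\begin{thm}\label{thm:fg}
For every pattern $L$, the group $A(L)$ is finitely generated.
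\end{thm}

\begin{proof}
Take an integer $P\ge k!\,\Delta(L)$ for which Proposition~\ref{prop:first} holds.
Let $H$ be the subgroup generated by the constant $\sum_i\pi_i(L_i(n))$ and the finitely many elements $\pi_i(p)$ with $p\le P$.
By Proposition~\ref{prop:first}, the functions $\pi_i\bmod H$ have thin supports.
By Proposition~\ref{prop:rigid} with $q=P!$, they vanish. Hence $A(L)=H$.
\end{proof}

\section{Product representations with respect to a pattern}

A finitely generated abelian group is separated by its characters of finite order, so we turn to those.
The next lemma can also be derived from~\cite{Te24}.
Because our relation is exact, we can reduce it directly to two terms.
Cancellation over a cube of dilations is used in~\cite{TT}, and the alignment of progressions by the
Chinese remainder theorem is as in~\cite[Section~4]{GR}.
We write $e(t)=\exp(2\pi\sqrt{-1}\,t)$.

\begin{lem}\label{lem:pret}
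Let $L$ be a pattern and $\ell\in\N$. Let $f_1,\dotsc,f_k:\N\to\ell^{-1}\Z/\Z$ be completely additive,
with $\sum_if_i(L_i(n))$ constant on $\N$.
Then for each $i$ there is a Dirichlet character $\chi_i$ such that $e(f_i(p))=\chi_i(p)$ outside a thin set of primes.
\end{lem}

\begin{proof}
By symmetry we treat $i=1$. Put $d_j=c_j-c_1$.
By \eqref{eq:common}, the sum $\sum_if_i(m+d_i)$ is constant for large $m\equiv c_1\pmod a$.
Complete additivity then gives, for each fixed positive $D\equiv1\pmod a$,
\begin{equation}\label{eq:dil}
\sum_if_i(y+d_iD)\text{ is constant for large $y$ with $D\mid y$ and }y\equiv c_1\ (\mathrm{mod}\ a).
\end{equation}

Consider the Laurent polynomial
\[Q(X)=\prod_{j=2}^k\bigl(1-X^{-2^{j-2}d_j}\bigr)=\pm X^\nu Q_0(X),\]
where $\nu\in\Z$ and $Q_0\in\Z[X]$ is monic with $Q_0(0)=\pm1$.
The element $X$ is a unit of the finite ring $(\Z/\ell\Z)[X]/(Q_0)$. So there is $K\in\N$ with
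\begin{equation}\label{eq:order}
X^K-1=Q_0Q_1\quad\text{in }(\Z/\ell\Z)[X],\qquad\deg Q_1\le K.
\end{equation}

Put $W=a\cdot(2^{k-1}(K+1))!$. For $0\le s\le K$ and $I\subset\{2,\dotsc,k\}$, define
\[D_{s,I}=1+W\Bigl(2^{k-1}s+\sum_{j\in I}2^{j-2}\Bigr),\qquad
y_{s,I}=y+W\Bigl(s-\sum_{j\in I}2^{j-2}d_j\Bigr).\]
The brackets in the definition of $D_{s,I}$ are distinct integers in $[0,2^{k-1}(K+1))$.
A prime dividing two of the $D_{s,I}$ would therefore divide $W$, which is impossible.
So the $D_{s,I}$ are pairwise coprime, and they are prime to $a$. The conditions
\[y\equiv c_1\pmod a,\qquad D_{s,I}\mid y_{s,I}\quad\text{for all }s,I\]
thus define a residue class modulo $M=a\prod D_{s,I}$. Let $y$ range over the large integers in this class.

By \eqref{eq:dil}, the sum $\sum_if_i(y_{s,I}+d_iD_{s,I})$ does not depend on $y$. Now
\[y_{s,I}+d_iD_{s,I}=y+Ws+d_i(1+2^{k-1}Ws)+W\sum_{j\in I}2^{j-2}(d_i-d_j).\]
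For $i\ge2$ this number is unchanged when $i$ is added to or removed from $I$.
Hence, on summing over $I$ with signs $(-1)^{|I|}$, the functions $f_2,\dotsc,f_k$ disappear.
Put $\phi(t)=f_1(y+Wt)$, and let $X$ act by $(X\phi)(t)=\phi(t+1)$.
We have shown that $(Q\phi)(s)$ is independent of $y$ for $0\le s\le K$.
By \eqref{eq:order}, so is
\[\pm(Q_1Q\phi)(0)=\phi(\nu+K)-\phi(\nu).\]
Thus there are distinct $b,b'\in\N$ such that $f_1(Mn+b)-f_1(Mn+b')$ is constant on $\N$.

The conclusion of Theorem~\ref{thm:tao} therefore fails for $G=e(f_1)$ and $G'=\overline G$.
So there are a character $\chi$, a sequence $x\to\infty$ and numbers $t=t(x)=O(x)$ with $\mathbb D(G,\chi(n)n^{it};x)=O(1)$.
If $j$ is a common multiple of $\ell$ and the order of $\chi$, then $\mathbb D(1,n^{ijt};x)=O(1)$.
The estimates in Section~2.3 force $t=O(1/\log x)$, and hence $\mathbb D(G,\chi;x)=O(1)$.
For all but finitely many $p$, both $G(p)$ and $\chi(p)$ are $j$th roots of unity. So they differ only on a thin set.
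\end{proof}

\begin{prop}\label{prop:finite}
Under the hypotheses of Lemma~\ref{lem:pret}, there is $m\in\N$ such that $f_i(r)=0$ whenever $r\equiv1\pmod{a_i^m}$.
\end{prop}

\begin{proof}
Let $q$ be a common multiple of $k!\,\Delta(L)$ and the moduli of the $\chi_i$.
Regard $\chi_i$ as a character modulo $q$, and factor it as $\prod_{p\mid q}\chi_{i,p}$.
For $p\mid q$, define a locally constant homomorphism $\psi_{i,p}:\Q_p^\times\to\R/\Z$ as follows.
On $\Z_p^\times$ let $e(\psi_{i,p})=\chi_{i,p}$. Then choose the values $\psi_{i,p}(p)$ so that
\[g_i=f_i-\sum_{p\mid q}\psi_{i,p}\]
vanishes at every prime dividing $q$. By Lemma~\ref{lem:pret}, $g_i$ has thin support.

The function $\Psi_p(z)=\sum_i\psi_{i,p}(L_i(z))$ is locally constant on the set $U_p$ obtained from $\Z_p$ by removing the roots of the $L_i$.
Since $0\in U_p$, there is $j$ such that every $\Psi_p$ is constant on $q^j\N$.
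Then $\sum_ig_i(L_i(q^jn))$ is constant on $\N$, and Proposition~\ref{prop:rigid} gives $g_i=0$ for all $i$.

Consequently $\sum_{p\mid q}\Psi_p(n)$ is constant on $\N$.
As $\N$ is dense in $\prod_{p\mid q}U_p$, each $\Psi_p$ is constant on $U_p$.
Suppose that $p\nmid a_i$. Then the root $-b_i/a_i$ lies in $\Z_p$, and near it all terms of $\Psi_p$ except the $i$th are constant.
So the homomorphism $\psi_{i,p}$ is constant on a punctured neighbourhood of $0$, and hence it is zero.
We conclude that $f_i=\sum_{p\mid a_i}\psi_{i,p}$, which implies the assertion.
\end{proof}

We can now answer Question~\ref{q:elliott}.

\begin{thm}\label{thm:main}
Let $L_i(n)=a_in+b_i$, $1\le i\le k$, where $a_i\in\N$, $b_i\in\Z$ and $a_ib_j\ne a_jb_i$ for $i\ne j$.
Let $N$ be an integer with $L_i(N)>0$ for all $i$. Then there is $m\in\N$ with the following properties.
\begin{enumerate}
\item For all $r_1,\dotsc,r_k\in\N$ with $r_i\equiv1\pmod{a_i^m}$, there are integers $n_1,\dotsc,n_s>N$
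and signs $\varepsilon_1,\dotsc,\varepsilon_s$ with sum zero such that
\[r_i=\prod_{j=1}^sL_i(n_j)^{\varepsilon_j},\qquad i=1,\dotsc,k.\]
\item Let $f_1,\dotsc,f_k$ be completely additive functions with values in an abelian group.
If $\sum_if_i(L_i(n))$ is constant for $n>N$, then $f_i(r)=0$ whenever $r\equiv1\pmod{a_i^m}$.
\end{enumerate}
\end{thm}

\begin{proof}
Replacing $n$ by $n+N$, we may assume that $L$ is a pattern and $N=0$.
Statement (1) then says that $\pi_i(r)=0$ for $r\equiv1\pmod{a_i^m}$.
It implies (2), because the homomorphism $(r_i)\mapsto\sum_if_i(r_i)$ vanishes on $\Gamma(L)$.

By Theorem~\ref{thm:fg} we can write $A(L)=\Z^d\oplus A_0$ with $A_0$ finite.
Apply Proposition~\ref{prop:finite} to the compositions of the $\pi_i$ with each of the finitely many characters of $A_0$.
We obtain one $m$ such that the $A_0$-component of $\pi_i(r)$ vanishes for all $r\equiv1\pmod{a_i^m}$.

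Next let $\rho:A(L)\to\Z$ be a homomorphism, and let $r$ be prime to $a_i$.
Let $\ell$ be a prime not dividing $a_i\varphi(a_i)$, where $\varphi$ is Euler's function.
Proposition~\ref{prop:finite}, applied to the functions $\ell^{-1}\rho\circ\pi_j\bmod1$, provides an exponent $m'$.
Euler's theorem then gives
\[\varphi(a_i^{m'})\,\rho(\pi_i(r))=\rho\bigl(\pi_i(r^{\varphi(a_i^{m'})})\bigr)\equiv0\pmod\ell.\]
Since $\ell\nmid\varphi(a_i^{m'})$, the integer $\rho(\pi_i(r))$ is divisible by $\ell$.
This holds for infinitely many $\ell$, so $\rho(\pi_i(r))=0$.
Hence the $\Z^d$-component of $\pi_i(r)$ vanishes as well.
\end{proof}

When every $a_i$ equals $1$ the congruences are empty. Taking $A=\R/\Z$ below answers Question~\ref{q:katai}.

\begin{cor}\label{cor:katai}
Let $h_1,\dotsc,h_k$ be distinct integers, and let $f_1,\dotsc,f_k$ be completely additive functions with values in an abelian group $A$.
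If $\sum_if_i(n+h_i)$ is constant for all large $n$, then $f_1=\dotsb=f_k=0$.
\end{cor}

\begin{cor}
In the setting of Theorem~\ref{thm:main}, let $R=\prod_iL_i^{e_i}$, where the integers $e_i$ have greatest common divisor $1$.
Then every positive integer $r\equiv1\pmod{(a_1\dotsm a_k)^m}$ is a product of numbers $R(n)^{\pm1}$ with $n>N$.
\end{cor}

\begin{proof}
Choose integers $t_i$ with $\sum_ie_it_i=1$.
By Theorem~\ref{thm:main}, the tuple $(r^{t_1},\dotsc,r^{t_k})$ lies in the group generated by the $L(n)$ with $n>N$.
Apply the homomorphism $(s_i)\mapsto\prod_is_i^{e_i}$.
\end{proof}

\begin{rem}
Congruence conditions cannot be avoided in Theorem~\ref{thm:main}.
For example, if $b_i=1$, then every integer that is a product of numbers $L_i(n)^{\pm1}$ is congruent to $1$ modulo $a_i$.
\end{rem}

\section{Limiting distributions}

Fix distinct $h_1,\dotsc,h_k\in\Z_+$ and real additive functions $f_1,\dotsc,f_k$, and put
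\[F(n)=f_1(n+h_1)+\dotsb+f_k(n+h_k).\]
By the \emph{law} of a function on $[1,x]$ we mean its distribution when $n$ is a uniformly chosen integer in $[1,x]$.

\begin{thm}\label{thm:ew}
The three statements below are equivalent.
\begin{enumerate}
\item For suitable reals $\alpha(x)$, the law of $F-\alpha(x)$ on $[1,x]$ converges weakly to a probability measure as $x\to\infty$.
\item For suitable reals $\alpha(x)$, these laws are tight along some sequence $x\to\infty$.
\item There are reals $\tau_i$ such that the functions $f_i^*=f_i-\tau_i\log$ satisfy
\[\sum_p\frac{\min(1,f_i^*(p)^2)}p<\infty,\qquad i=1,\dotsc,k.\]
\end{enumerate}
Moreover, $F$ itself has a limiting distribution if and only if \textup{(3)} holds, $\sum_i\tau_i=0$, and the series $\sum_p\gamma_p$ converges, where
\[\gamma_p=\frac1p\sum_{i:\ |f_i^*(p)|\le1}f_i^*(p).\]
\end{thm}

\begin{proof}
(3) $\Rightarrow$ (1) This direction is standard. Put $\tau=\sum_i\tau_i$ and
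\begin{equation}\label{eq:alpha}
\alpha(x)=\tau\log x+\sum_{p\le x}\gamma_p,\qquad X_p(z)=\sum_if_i^*\bigl(p^{v_p(z+h_i)}\bigr)-\gamma_p,
\end{equation}
where $z\in\Z_p\setminus\{-h_1,\dotsc,-h_k\}$.
Let $\xi\in[0,1]$ and $z_p\in\Z_p$ be independent and uniformly distributed.
For fixed $K$, the law of $\tau\log(n/x)+\sum_{p\le K}X_p(n)$ on $[1,x]$ tends to that of $\tau\log\xi+\sum_{p\le K}X_p(z_p)$.

The rest of $F(n)-\alpha(x)$ tends to $0$ in probability when $x\to\infty$ and then $K\to\infty$.
Indeed, the primes $p>K$ with $|f_i^*(p)|>1$, and the squares of primes $p>K$, divide a vanishing proportion of the numbers $n+h_i$.
The contribution of the other primes $p>K$ is controlled by Theorem~\ref{thm:mom}(1) with $j=2$.
Hence the law of $F-\alpha(x)$ tends to that of
\begin{equation}\label{eq:limit}
\tau\log\xi+\sum_pX_p(z_p),
\end{equation}
where the series converges almost surely by the three series theorem.

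(1) $\Rightarrow$ (2) is immediate.

(2) $\Rightarrow$ (3) Suppose that (3) fails, and let $x$ run through the sequence in (2).
Let $\eta>0$ be a sufficiently small constant depending only on $k$.
Below, implied constants depend only on $k$, and $x$ is large in terms of $\eta$.

\emph{Step 1: normalization.} For $\sigma>0$ put
\[D_i(\sigma)=\min_{\lambda\in\R}\sum_{p\le x}\frac{\min\bigl(1,(f_i(p)/\sigma-\lambda\log p)^2\bigr)}p.\]
This is a continuous non-increasing function of $\sigma$, and it tends to $0$ as $\sigma\to\infty$.

If (3) fails for the index $i$, then $D_i(\sigma)\to\infty$ as $x\to\infty$, for each fixed $\sigma$.
Otherwise $D_i(\sigma)$ would be bounded along a subsequence on which the minimizing $\lambda$ has a limit in $[-\infty,\infty]$.
By Fatou's lemma, a finite limit would give (3) for this index, and an infinite limit would give $\sum_p1/p<\infty$.

Hence there is $\sigma=\sigma(x)\to\infty$ with $\max_iD_i(\sigma)=\eta$.
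After passing to a subsequence and renumbering, $D_1(\sigma)=\eta$.
Let $\lambda_i$ attain the minimum in $D_i(\sigma)$, and put
\[g_i=f_i/\sigma-\lambda_i\log.\]
Since $f_i(p)/\sigma\to0$ for each $p$, Fatou's lemma shows in the same way that $\lambda_i\to0$.
So $g_i(r)\to0$ for every fixed $r\in\N$.

By tightness, the proportion $\delta$ of $n\le x$ with $|F(n)-\alpha(x)|>\sqrt\sigma$ tends to $0$.
Choose $w\to\infty$ so slowly that
\[w\le\sqrt{\log x},\qquad w\delta\to0,\qquad\max_i|\lambda_i|\log w\to0,\]
and adopt the notation of Section~4.
Then $\sum_ig_i(n+h_i)-\beta\to0$ in $\PP$-probability, where $\beta=\alpha(x)/\sigma-\sum_i\lambda_i\log x$.

We may ignore higher prime powers.
Those up to a fixed $K$ contribute $o(1)$, and by \eqref{eq:class} the larger ones occur with a probability that is small when $K$ is large.
Thus there is an event $\mathcal G$ with $\PP(\mathcal G)\to1$ on which, uniformly,
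\begin{equation}\label{eq:Y}
Y:=\sum_i\ \sum_{p\mid n+h_i,\ p\le x}g_i(p)=\beta+o(1).
\end{equation}

\emph{Step 2: an upper bound for a variance.}
Let $\theta=\eta^{1/6}$. For $p\le x$ put
\[u_i(p)=\max(-1,\min(1,g_i(p))),\qquad v_i(p)=g_i(p)1_{|g_i(p)|\le\theta},\]
and let $S_i=\{p\le x:|g_i(p)|>\theta\}$.
Then $u_i$, $v_i$ and $1_{S_i}$ are weights, with $\|u_i\|^2,\|v_i\|^2\le\eta$ and $\mu(S_i)\le\eta^{2/3}$. Define
\[U=\sum_i\tilde u_i(n+h_i),\qquad V=\sum_i\tilde v_i(n+h_i),\qquad Z=\sum_i\omega_{S_i}(n+h_i).\]
By \eqref{eq:mom} and Lemma~\ref{lem:sets},
\begin{gather*}
\E U^2\ll\eta,\qquad\E U^4\ll\eta,\qquad\E V^4\ll\eta^{4/3},\\
\PP(Z\ge1)\ll\eta^{2/3},\qquad\PP(Z\ge2)\le\E Z(Z-1)\ll\eta^{4/3}.
\end{gather*}

Let $J$ be the sum of $g_i(p)$ over the $Z$ pairs $(i,p)$ with $p\in S_i$ and $p\mid n+h_i$.
By \eqref{eq:Y}, there is a number $\beta'$ with $V+J=\beta'+o(1)$ on $\mathcal G$.
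The event $\mathcal G\cap\{Z=0\}\cap\{|V|\le1/4\}$ is non-empty, so $|\beta'|\le1/4+o(1)$.
Let $\mathcal B$ be the event that one of these pairs has $|g_i(p)|>1$.
On $\mathcal B\cap\mathcal G$ we must have $Z\ge2$ or $|V|\ge1/2$. Therefore
\[\PP(\mathcal B\cup\mathcal G^c)\ll\eta^{4/3}.\]

Outside $\mathcal B$, the difference $U-Y$ is constant.
So there is a number $\beta''$ with $U=\beta''+o(1)$ on $\mathcal G\setminus\mathcal B$, and Chebyshev's inequality gives $|\beta''|\ll\sqrt\eta$.
By the Cauchy--Schwarz inequality,
\[\E(U-\beta'')^2\le o(1)+\bigl(\E(U-\beta'')^4\bigr)^{1/2}\,\PP(\mathcal B\cup\mathcal G^c)^{1/2}\ll\eta^{7/6}.\]
Now $\E U=o(1)$, and the summands of $U$ are asymptotically orthogonal by Lemma~\ref{lem:orth}. It follows that
\begin{equation}\label{eq:upper}
\E\,\tilde u_1(n)^2\ll\eta^{7/6}.
\end{equation}

\emph{Step 3: a lower bound for the same variance.}
Let $x/w\le y\le x$ and $\lambda\in\R$. We claim that
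\[\Sigma:=\sum_{p\le y}\frac{(u_1(p)-\lambda\log p)^2}p\ge\frac\eta5.\]
We may assume $\Sigma\le\eta$. Then $\lambda^2\sum_{p\le y}(\log p)^2/p\le4\eta$, and so $|\lambda|\log y\le1/2$.
Considering the cases $|g_1(p)|\le1$ and $|g_1(p)|>1$ separately, we find that
\[\min\bigl(1,(g_1(p)-\lambda\log p)^2\bigr)\le4(u_1(p)-\lambda\log p)^2\qquad(p\le y).\]
Since $D_1(\sigma)=\eta$ and the primes in $(y,x]$ have mass $o(1)$, this gives $4\Sigma\ge\eta-o(1)$. The claim follows.

Theorem~\ref{thm:mom}(2) and \eqref{eq:avg} now yield $\E\,\tilde u_1(n)^2\gg\eta$.
For small $\eta$ this contradicts \eqref{eq:upper}, and so (3) holds.

Finally, by what we have proved, $F$ has a limiting distribution if and only if (3) holds and the function $\alpha(x)$ in \eqref{eq:alpha} has a finite limit.
Since $\sum_{p\le x}\gamma_p=O(\log\log x)$, the latter means that $\tau=0$ and that $\sum_p\gamma_p$ converges.
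\end{proof}

Hildebrand~\cite{H88} proved the conjecture of Erd\H os that an additive function with $f(n+1)-f(n)\to0$ along a set of density one is a multiple of the logarithm.
For completely additive functions this extends to any number of terms.

\begin{cor}\label{cor:log}
Suppose that the $f_i$ are completely additive, and that $F(n)\to0$ along a set of upper density one.
Then $f_i=\tau_i\log$ for some reals $\tau_i$ with $\sum_i\tau_i=0$.
\end{cor}

\begin{proof}
Along some sequence $x\to\infty$ the law of $F$ tends to a point mass.
So statement (3) of Theorem~\ref{thm:ew} holds, and the random variable \eqref{eq:limit} is almost surely constant.
Its summands are independent, so each of them is almost surely constant.
Thus $\tau=0$, and for every $p$ the locally constant function $\sum_if_i^*(p)v_p(z+h_i)$ is constant on $\Z_p\setminus\{-h_1,\dotsc,-h_k\}$.
Letting $z\to-h_i$ gives $f_i^*(p)=0$.
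\end{proof}

\begin{rem}
K\'atai also made a stronger conjecture (see~\cite{CKP}), in which $F(n)$ is only assumed to tend to $0$ modulo $1$,
and the conclusion is that $f_i\equiv\tau_i\log\pmod1$.
Corollaries~\ref{cor:katai} and~\ref{cor:log} prove its exact form and its real-valued analogue.
The stronger conjecture itself is not settled here.
\end{rem}

\end{document}
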